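\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pol}{\mathcal{P}}
\DeclareMathOperator{\codim}{codim}

\title{Stability and finiteness of singularities\\ of convex hulls in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
We prove that the convex hull of a generic closed smooth submanifold of
affine space, of any dimension and codimension, is stable under
bi-Lipschitz homeomorphisms of the space which respect its singularities,
and is equivalent in the same sense to a semialgebraic body. For given
dimension and codimension, the singularities of such hulls have finitely
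many topological types if and only if the codimension is one or two. The
proofs rest on a general principle: every first-order statement about a
smooth map on a cube is locally constant on an open dense set of maps.
Bi-Lipschitz stability therefore holds for every set obtained from a
generic smooth map by a first-order construction.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed smooth $k$-dimensional submanifold of $\R^n$. The
boundary of its convex hull is assembled from pieces of $M$ and families
of simplexes with vertices on $M$, and it is usually singular where the
pieces meet. Arnold asked for a classification of these singularities when
$M$ is generic \cite[Problem 1972-12]{Ar}.

Up to diffeomorphism there is no discrete answer, because moduli appear.
For smooth maps the same difficulty is met by the Thom--Mather theory
\cite{GWPL}: a generic map is topologically stable, and its germs belong
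to a finite list of topological types. We determine, for all $k$ and $n$,
which of these two statements hold for convex hulls.

Stability always holds, even with bi-Lipschitz homeomorphisms. The
homeomorphisms preserve the hull, the submanifold, the singular set of the
boundary, and the dimensions of faces and normal cones. Finiteness holds
in codimensions one and two, whatever the dimension. It fails in every
greater codimension, beginning with curves in $\R^4$.

\medskip

{\bf Smooth classification.} Convex hulls of generic curves and surfaces
in $\R^3$ were described by Sedykh \cite{S0} and Zakalyukin \cite{Z}. For
surfaces there is already a numerical modulus. Hypersurfaces in $\R^4$
were treated by Sedykh \cite{S1} and Bogaevsky \cite{B}. By \cite{B} their
singularities have no functional moduli, although one of them has at least
nine numerical ones. In codimensions one and two functional moduli occur
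for every $n\ge5$ \cite{S4}; see \cite{S2} for further results on moduli.
So the homeomorphisms in our theorems cannot be replaced by
diffeomorphisms.

\medskip

{\bf Topological classification.} Looijenga \cite{Loo} proved that the
family of height functions of a generic submanifold is topologically
stable. This controls the set of support hyperplanes. The stratifications
it leads to, and the decomposition of the hull of a hypersurface into
families of simplexes, were studied by Romero Fuster and Robertson
\cite{RF,RRF}. These are the earlier results closest to ours. Families of
faces have also been studied for semialgebraic bodies \cite{PSW} and,
numerically, for hulls of curves \cite{CKLS}.

The hull of an embedding $f$ is the image of the map
$(x_i,\lambda_i)\mapsto\sum\lambda_if(x_i)$. The Thom--Mather theory does
not apply to this map. It is far from generic, and it degenerates when the
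points $x_i$ collide or the weights $\lambda_i$ vanish.

\medskip

{\bf First-order constructions.} We use instead the fact that the hull is
described in terms of $f$ by polynomial inequalities and quantifiers.
Grigoriev \cite{Gr} proved that the real field with a restricted smooth
function taken from a residual set is o-minimal and model complete, and
sketched applications; see also Le Gal \cite{LG}. That theorem concerns
one function at a time. Stability requires control of {\it all\/} nearby
functions, including those which generate no o-minimal structure.

We show that each first-order statement keeps its truth value on a whole
neighborhood of a function from a residual set. Such a neighborhood
contains polynomials, so facts of semialgebraic geometry pass to generic
smooth maps. In the same way a triviality theorem for definable families
becomes a stability theorem in the space of all smooth maps. We also prove
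that constructions performed near finitely many points give only finitely
many topological types. The codimension of $M$ decides whether a germ of
the hull is such a construction, with a bounded number of points.

\medskip

{\bf Terminology.} Smooth means $C^\infty$. A closed manifold is compact
and has no boundary. A property of maps is {\it generic\/} if it holds on
an open dense set in the $C^\infty$ topology. A set is {\it residual\/} if
it contains a countable intersection of open dense sets.

\medskip

{\bf Organization of the paper.} Section~\ref{sc1} states the results on
convex hulls, Theorems~\ref{T1} and~\ref{T2}. Section~\ref{sc2} states the
general Theorems~\ref{T3}, \ref{T4} and~\ref{T5} to which they are
reduced. Section~\ref{sc3} contains the proofs.

\section{Convex hulls of generic submanifolds}
\label{sc1}

\subsection*{Marked hulls and their equivalence}

Let $M$ be a closed manifold of dimension $k$, where $1\le k<n$, and let
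$f:M\to\R^n$ be a smooth embedding.

\begin{defin}
Let $K$ be the convex hull of $f(M)$. Let $\Sigma\subset\partial K$ be the
set of points near which $\partial K$ is not a smooth hypersurface. Let
$K_{ij}\subset\partial K$ be the set of points which lie in the relative
interior of an $i$-dimensional face and have a $j$-dimensional normal
cone. The finite tuple $(K,f(M),\Sigma,(K_{ij}))$ is the {\it marked
hull\/} of $f$.
\end{defin}

\begin{defin}
Two tuples of subsets of $\R^n$ are {\it Lipschitz equivalent\/} if a
bi-Lipschitz homeomorphism of $\R^n$ takes each set of the first onto the
corresponding set of the second. Two germs of tuples have the same {\it
topological type\/} if they are related in this way by a germ of a
homeomorphism of $\R^n$.
\end{defin}

\begin{defin}
A tuple $X(g)$ depending on a map $g$ is {\it Lipschitz stable\/} at $f$
if for all $g$ near $f$ there are homeomorphisms $h_g$ of $\R^n$,
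bi-Lipschitz with a common constant, such that $h_g$ takes $X(f)$ onto
$X(g)$, $h_f=\mathrm{id}$, and $h_g(y)$ is continuous in $(g,y)$.
\end{defin}

\subsection*{Results}

\begin{theorem}
\label{T1}
For a generic embedding $f:M\to\R^n$:

{\rm1)} the marked hull is Lipschitz stable at $f$;

{\rm2)} it is Lipschitz equivalent to the marked hull of a semialgebraic
submanifold, all of whose sets are semialgebraic;

{\rm3)} its sets are unions of strata of a finite Whitney stratification
of $\R^n$ with smooth strata.
\end{theorem}

\begin{theorem}
\label{T2}
{\rm1)} If $n-k\le2$, there is a finite list of topological types,
depending only on $k$ and $n$, with the following property. For every
closed $k$-manifold $M$ and a generic embedding $M\to\R^n$, the germ of
the marked hull at each point of $\partial K$ belongs to the list.

{\rm2)} If $n-k\ge3$, there is no such list, even for the pair
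$(K,\Sigma)$. For every $N$ there is a non-empty open set of embeddings
$S^k\to\R^n$ for which $\partial K\setminus\Sigma$ has at least $N$
connected components in each sufficiently small neighborhood of some point.
\end{theorem}

\begin{remark}
The proof does not produce the list explicitly. Finiteness is asserted for
topological types only, not for Lipschitz types.
\end{remark}

\section{Reducing to first-order constructions}
\label{sc2}

\subsection*{Constructions and sentences}

Put $I=[-1,1]$ and $\E=C^\infty(\R^q,\R^p)$, with uniform convergence of
all derivatives on compact sets. This is a Fr\'echet space in which
polynomial maps are dense. Fix a countable real closed field
$\K\subset\R$; it may be chosen to contain any given finite set of numbers.

\begin{defin}
A {\it formula\/} is built from polynomial equations and inequalities with
coefficients in $\K$, and from the relations
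``$x\in I^q$ and $y=\partial^\alpha F_j(x)$'', by Boolean operations and
quantifiers over $\R$. A formula with $n$ free variables assigns a set
$X(F)\subset\R^n$ to each $F\in\E$ and is called a {\it construction}. A
formula without free variables is a {\it sentence}.
\end{defin}

\begin{theorem}
\label{T3}
There is a residual set of maps $F_0\in\E$ such that each sentence has
constant truth value on some neighborhood of $F_0$. In particular, each
sentence is locally constant on an open dense subset of $\E$.
\end{theorem}

The neighborhood depends on the sentence.

\subsection*{Stability}

\begin{theorem}
\label{T4}
Let $X=(X_1,\dots,X_m)$ be a tuple of constructions in $\R^n$. For generic
$F\in\E$ the tuple $X$ is Lipschitz stable at $F$, and the sets $X_i(F)$
are unions of strata of a finite Whitney stratification of $\R^n$ with
smooth strata.
\end{theorem}

\begin{remark}
Besides convex hulls, this applies to Minkowski sums, secant varieties,
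shadows, medial axes and symmetry sets of closed submanifolds, to images
and Pareto sets of maps, and to any finite iteration of these operations.
\end{remark}

\subsection*{Local finiteness}

\begin{defin}
A {\it window\/} is a pair $w=(c,\varepsilon)$, where
$c=(c_1,\dots,c_p)\in(\R^q)^p$ and $\varepsilon>0$. For $F\in\E$ define
$F^w\in\E$ by $F^w_j(x)=F_j(c_j+\varepsilon x)$. The window is {\it
rational\/} if all its coordinates are.
\end{defin}

Thus $X(F^w)$ depends only on the restrictions of the components $F_j$ to
small cubes with centers $c_j$.

\begin{theorem}
\label{T5}
There is a residual set $\mathcal G\subset\E$ with the following property.
For each tuple of constructions $X$ there is a finite list of topological
types such that, for all $F\in\mathcal G$, all $c^0\in(\R^q)^p$, and all
rational windows $w$ sufficiently close to $(c^0,0)$, every germ of
$X(F^w)$ belongs to the list.
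\end{theorem}

Here the required closeness depends on $F$ and $c^0$, but the list does not.

\section{Proofs}
\label{sc3}

\subsection*{Known results}

We use standard properties of semialgebraic sets \cite{BCR}. Their
stratifications are always finite Whitney stratifications with smooth
connected semialgebraic strata. By Thom's first isotopy lemma \cite{GWPL},
a Whitney stratified manifold is locally the product of a stratum and any
slice transversal to it. A transversal map covers such a slice. This gives
the following fact.

\begin{itemize}
\item[(T)] Let $S$ be a union of strata. If a smooth map $\Phi$ is
transversal to the stratification at $z$ and $\Phi(z)\in\overline S$, then
$z\in\overline{\Phi^{-1}(S)}$.
\end{itemize}

An expansion of a real closed field is {\it o-minimal\/} if each definable
subset of the line is a finite union of points and intervals. We need the
following theorems.

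\begin{itemize}
\item[(O1)] O-minimal expansions of real closed fields have $C^2$ cell
decomposition and definable choice. Every definable set has a definable
triangulation compatible with finitely many given definable subsets
\cite{vdD}.

\item[(O2)] If $Y,Y'$ are disjoint $C^2$ manifolds definable in an
o-minimal expansion of $\R$, the points of $Y$ at which $Y'$ is not
Whitney regular over $Y$ form a set of dimension less than $\dim Y$
\cite{Loi}.

\item[(O3)] An o-minimal expansion of the real field either defines the
exponential function or is polynomially bounded \cite{Mi}.

\item[(O4)] Let $X_t$, $t\in\R$, be a family of finite tuples of subsets
of $\R^n$, definable in a polynomially bounded o-minimal expansion of the
real field. There is a finite partition of $\R$ into points and intervals
such that, for $a$ and $b$ in the same part, a definable bi-Lipschitz
homeomorphism of $\R^n$ takes $X_b$ onto $X_a$. This is Valette's
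bi-Lipschitz version of Hardt's theorem \cite{V1},
\cite[Theorem 5.5]{V2}; on trivializing several subsets at once, compare
\cite[Remark 3.2.13]{V3}.

\item[(O5)] The real field with restricted analytic functions is o-minimal
\cite{Ga,vdD1}. Hence the discrete fibers of a family definable in it have
uniformly bounded cardinality.
\end{itemize}

\subsection*{Basic sets}

Following Grigoriev and Yakovenko \cite{GY,Gr}, we handle colliding points
by divided differences. The divided difference
$[\theta_0,\dots,\theta_j]\varphi$ of a smooth function of one variable is
smooth in the nodes, including coinciding ones. Its derivative in
$\theta_i$ is $[\theta_0,\dots,\theta_j,\theta_i]\varphi$. For functions
of several variables we take divided differences in each variable in turn.

Let $\Pol_D\subset\E$ be the space of polynomial maps of degree at most
$D$ in each variable. For $\theta=(\theta_0,\dots,\theta_D)$, Newton
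interpolation with nodes $\theta$ in each variable gives a linear
projection $R_\theta:\E\to\Pol_D$, smooth in $\theta$. The maps $F$ and
$R_\theta F$ have the same divided differences whenever the nodes in each
variable form a sub-tuple of $\theta$. The operator $R_0$ truncates the
Taylor series at the origin.

An {\it elementary function\/} $e(z,F)$ of $z\in\R^s$ is a polynomial over
$\K$ in $z$ and in divided differences of the $F_j$ whose nodes are
coordinates of $z$, repetitions allowed. Partial derivatives of elementary
functions are elementary. A {\it basic set\/} $A=A(F)\subset I^s$ is given
by a finite Boolean combination of inequalities $e(z,F)>0$. Basic sets are
constructions, since divided differences can be expressed through values
of derivatives.

Let $\theta(z)$ list each coordinate of $z$ exactly $r$ times, let
$D=rs-1$, and put
$$
\Phi_F:\R^s\to\R^s\times\Pol_D,\qquad \Phi_F(z)=(z,R_{\theta(z)}F).
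$$
Elementary functions are exactly the compositions of polynomials over $\K$
with such maps, for $r$ large enough. So basic sets are exactly the sets
$$
A(F)=\Phi_F^{-1}(S),
$$
where $S\subset I^s\times\Pol_D$ is semialgebraic over $\K$. Increasing
$r$ replaces $S$ by its preimage under a submersion and preserves its
codimension.

For each $s$, $r$ and each stratification of $\R^s\times\Pol_D$ defined
over $\K$, consider the set of $F$ for which $\Phi_F$ is transversal to
the stratification at all points of $I^s$. We call it a {\it
transversality set}. It is open by Whitney's condition (a) and compactness
of $I^s$. It is dense by Sard's theorem, because
$\Phi_{F+P}=\Phi_F+(0,P)$ for $P\in\Pol_D$. There are countably many
transversality sets. A map lying in all of them is called {\it
transversal}; such maps form a residual set.

\begin{defin}
Let $U_1\supset U_2\supset\cdots$ be non-empty subsets of $\E$. A property
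holds {\it eventually\/} if it holds for all $F\in U_\nu$ for some $\nu$.
The sequence is {\it admissible\/} if:

(A1) each transversality set contains some $U_\nu$;

(A2) whenever $\codim S\ge s$, the number of points of $\Phi_F^{-1}(S)$ is
eventually equal to a finite constant.
\end{defin}

Lemmas~\ref{L1}--\ref{L5} refer to a fixed admissible sequence. All their
assertions are understood to hold eventually, and sets which eventually
coincide are identified. Lemmas~\ref{L1} and~\ref{L2} use only (A1).

We write $\dim A\le d$ if $A=\Phi_F^{-1}(S)$ with $\codim S\ge s-d$. Then
$A$ is a finite union of smooth manifolds of dimension at most $d$, and is
empty if $d<0$. This property passes to basic subsets and finite unions.

\begin{lemma}
\label{L1}
If $A=\Phi_F^{-1}(S)$, then $\overline A=\Phi_F^{-1}(\overline S)$. If
$\dim A\le d$, then $\dim(\overline A\setminus A)\le d-1$.
\end{lemma}

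\begin{proof}
Apply (T) to a stratification compatible with $S$, and use the inequality
$\dim(\overline S\setminus S)<\dim S$.
\end{proof}

\subsection*{Fibers and complements}

The next lemmas follow the scheme of Gabrielov's theorem of the complement
\cite{Ga}: fiber cutting, and then counting of points in fibers as in
\cite{DS}. We have to check that the same formulas and the same bounds
serve all $F\in U_\nu$. Below, $\pi:\R^s\to\R^l$ is a coordinate projection.

\begin{lemma}
\label{L2}
Let $A$ be basic and $\dim A\le d$. There are basic sets $A',B\subset A$
such that:

{\rm(a)} $\dim A'\le d-1$;

{\rm(b)} $B$ is a smooth $d$-manifold, possibly empty, $\pi|_B$ is an
immersion, and a fixed finite list of elementary functions vanishes on $B$
and has differentials of rank $s-d$ at each point of $B$;

{\rm(c)} each connected component of each fiber of $\pi|_A$ either meets
$A'$ or is a single point of $B$.

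Consequently $\pi(A)=\bigcup_{j\le d}\pi(B_j)$, where $B_j$ satisfies
{\rm(b)} with $j$ in place of $d$, and $\dim B_j\le j$.
\end{lemma}

\begin{proof}
Write $A=\Phi_F^{-1}(S)$ with $\codim S\ge s-d$. Take a stratification
compatible with $S$, and let $S^0$ be the union of the strata in $S$ of
codimension $s-d$. Let $g_1,\dots,g_a$ generate the ideal of polynomials
vanishing on $S^0$. The set $\overline S\setminus S^0$, and the set of
points of $S^0$ where the $dg_i$ have rank less than $s-d$, have
codimension greater than $s-d$. So both lie in the zero set of a
polynomial $\delta\ge0$, and this zero set can be taken of codimension
greater than $s-d$. We use the same letters for the compositions of $g_i$
and $\delta$ with $\Phi_F$.

The set $A^0=A\cap\{\delta>0\}$ is open in $A$. By transversality it is a
$d$-manifold whose tangent spaces are given by $dg_1=\dots=dg_a=0$. The
function $\delta$ vanishes on $\overline A\setminus A^0$. Put
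$\delta_0=\delta$ and $\delta_j=(2+z_j)\delta$ for $1\le j\le s$. Define
\begin{align*}
E_j&=\{z\in A^0:\ \operatorname{rank}\pi|_{T_zA^0}\ge j\},\\
C_j&=\{z\in A^0:\ d\delta_j=0\text{ on }T_zA^0\cap\ker\pi\}.
\end{align*}
These sets are given by ranks of matrices with elementary entries, so they
are basic. Let $B=E_d$. Let $A'$ be the union of $A\setminus A^0$ and the
boundaries, relative to $A^0$, of all the $E_j$ and $C_j$. Then (b) is
clear. Lemma~\ref{L1}, applied to $E_j$, $C_j$ and their complements in
$A^0$, gives (a).

Let $\Gamma$ be a component of a fiber which does not meet $A'$. Near each
point of $\Gamma$ the map $\pi|_{A^0}$ has constant rank. Hence $\Gamma$
is a connected manifold with tangent spaces $T_zA^0\cap\ker\pi$. As
$\Gamma$ is closed in $A$, each $\delta_j$ vanishes on
$\overline\Gamma\setminus\Gamma$. It is positive on $\Gamma$, so it has a
maximum there. Thus $\Gamma$ meets $C_j$. It does not meet the boundary of
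$C_j$, so $\Gamma\subset C_j$. All the $\delta_j$ are therefore constant
on $\Gamma$, and so are all the $z_j$. Hence $\Gamma$ is a point at which
$\pi|_{A^0}$ is an immersion. This proves (c).

By (c), $\pi(A)=\pi(B)\cup\pi(A')$. The last assertion follows by induction.
\end{proof}

For a set $J$ of $d$ coordinates on $\R^l$, let $B_J\subset B$ be the open
basic set on which these coordinates define a local diffeomorphism
$\pi_J:B\to\R^d$. The sets $B_J$ cover $B$.

\begin{lemma}
\label{L3}
For a basic set $A$, the number of connected components of a fiber of
$\pi|_A$ is bounded independently of the fiber and of $F$.
\end{lemma}

\begin{proof}
Let $\dim A\le d$ and use induction on $d$, for all projections at once.
The case $d=0$ is (A2). For $d\ge1$, by Lemma~\ref{L2} and the induction
hypothesis for $A'$, it suffices to bound the number of points in a fiber
of $\pi_J|_{B_J}$.

Omit one coordinate $z_j$ from $J$, and let $\pi'$ be the resulting
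projection. The fibers of $\pi'|_{B_J}$ are one-dimensional manifolds on
which $z_j$ has no critical points. So $z_j$ is injective on each of their
components, and it suffices to bound the number of these components. None
of them is a point. By Lemma~\ref{L2} for $B_J$ and $\pi'$, all of them
meet a basic subset of $B_J$ of dimension at most $d-1$. The induction
hypothesis for this subset gives the bound.
\end{proof}

Call the sets $\pi(A)\subset I^l$ {\it existential}. They are closed under
finite unions, intersections, products and projections.

\begin{lemma}
\label{L4}
The complement in $I^l$ of an existential set $X$ is existential. If
$l=0$, then $X$ is eventually empty or eventually non-empty.
\end{lemma}

\begin{proof}
If $l=0$, Lemma~\ref{L2} gives $X=\pi(B_0)$, and (A2) applies. Let
$l\ge1$ and use induction on $l$. By Lemma~\ref{L2} we may assume that
$X=\pi(B)$, where $\pi$ immerses the $d$-manifold $B$ and $d\le l$.

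\smallskip
{\bf Case $d<l$.} We may replace $B$ by $B_J$. By Lemma~\ref{L3}, the
fibers of the projection $X\to I^d$ to the coordinates $J$ have at most
$L$ points, for some $L$. The set $Y_m\subset I^d$ over which there are at
least $m$ points is existential. By induction, so is its complement. A
point $y$ is outside $X$ if and only if, for some $m\le L$, its projection
is outside $Y_{m+1}$ and its fiber contains $m$ distinct points of $X$
different from $y$. This condition is existential.

It follows that the lemma holds for every existential subset of $I^l$ of
measure zero, since for such a set the manifold $B_l$ is empty.

\smallskip
{\bf Case $d=l$.} Now $X$ is open. Write $y=(y',\tau)\in I^{l-1}\times I$
and put
$$
Z=\pi(\overline B\setminus B)\cup\{\tau=\pm1\}.
$$
By Lemma~\ref{L1} this is an existential set of measure zero. It contains
$\overline X\setminus X$. By Lemma~\ref{L3}, each fiber $Z_{y'}\subset I$
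has at most $L$ components, for some $L$. Let $Y_m$ now be the set of $y'$
for which $Z_{y'}$ has at least $m$ points. If $y'\in Y_{L+1}$, then
$Z_{y'}$ contains an interval. So $Y_{L+1}$ has measure zero by Fubini's
theorem, and $Z'=Z\cup(Y_{L+1}\times I)$ is an existential set of measure
zero. The previous case, applied to $Z'\cap X$, shows that $Z'\setminus X$
is existential.

For $y'\notin Y_{L+1}$ we have $Z_{y'}=\{\tau_1<\dots<\tau_m\}$ with
$2\le m\le L$. Each interval $(\tau_j,\tau_{j+1})$ either lies in $X_{y'}$
or misses it. Consider the existential set
$$
T_{mj}=\{(y',\tau):\ \exists\,\tau_1<\dots<\tau_m\text{ in }Z_{y'}
\text{ with }\tau_j<\tau<\tau_{j+1}\},
$$
and let $Y_{mj}\subset I^{l-1}$ be the projection of $T_{mj}\cap X$. Then
$$
I^l\setminus(X\cup Z')=\bigcup_{1\le j<m\le L}
\{(y',\tau)\in T_{mj}:\ y'\notin Y_{m+1}\cup Y_{mj}\}.
$$
This set is existential by induction.
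\end{proof}

From now on we identify $\R$ with $(-1,1)$, when convenient, by the
semialgebraic diffeomorphism $y\mapsto y/\sqrt{1+y^2}$.

\begin{lemma}
\label{L5}
Every construction eventually coincides with an existential set. Every
sentence is eventually true or eventually false. The eventually true
sentences form a consistent theory, all of whose models are o-minimal
expansions of real closed fields.
\end{lemma}

\begin{proof}
Polynomial conditions are basic. The graphs of $\partial^\alpha F_j$ are
existential, because a derivative is a rational multiple of a divided
difference with repeated nodes. The first two assertions now follow from
Lemma~\ref{L4} by induction on the formula.

Any finite number of eventually true sentences hold on some non-empty
$U_\nu$, so the theory is consistent. For a construction in the variables
$(y,\tau)$, Lemma~\ref{L3} gives an $L$ such that the sentence ``the fiber
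over each $y$ is a union of at most $L$ points and intervals'' is
eventually true. This is o-minimality.
\end{proof}

\subsection*{Proof of Theorem \ref{T3}}

Let $F_0$ be transversal, and let $U_\nu$ be a decreasing base of its
neighborhoods. Condition (A1) holds because transversality sets are open.

To check (A2), let $\codim S\ge s$ and take a stratification compatible
with $S$. The compact set $\Phi_{F_0}(I^s)$ misses the strata of
codimension greater than $s$, and these contain $\overline S\setminus S$.
So $\Phi_{F_0}^{-1}(\overline S)$ is compact and consists of points at
which $\Phi_{F_0}$ meets a stratum of $S$ of codimension $s$
transversally. There are finitely many such points. For $F$ near $F_0$,
the implicit function theorem gives exactly one point of $\Phi_F^{-1}(S)$
near each of them. By compactness there are no others.

Thus the sequence is admissible, and Lemma~\ref{L5} proves the theorem.
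\qed

\begin{lemma}
\label{L6}
If $F_0$ is transversal, the real field with the functions
$\partial^\alpha F_0|_{I^q}$ is o-minimal and polynomially bounded.
\end{lemma}

\begin{proof}
O-minimality, which is Grigoriev's theorem \cite{Gr}, is contained in
Lemma~\ref{L5}. If the structure is not polynomially bounded, by (O3) some
formula $\psi$ with real parameters defines the exponential. Consider the
sentence ``for some values of the parameters, $\psi$ defines a
differentiable function $u:\R\to\R$ with $u'=u$ and $u(0)=1$''. It holds
near $F_0$, hence for some polynomial map. By the Tarski--Seidenberg
theorem the exponential would then be semialgebraic, which is false.
\end{proof}

\subsection*{Proof of Theorem \ref{T4}}

{\bf Stability.} Let $V\subset\E$ be open and non-empty. We find a
non-empty open subset of $V$ at all points of which $X$ is Lipschitz stable.

Regard a pair of maps as one map to $\R^{2p}$, and choose a transversal
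pair $(F_0,F_1)$ with $F_0\in V$. Put $F_t=(1-t)F_0+tF_1$. The family
$X(F_t)$ is definable in the structure generated by the pair. By
Lemma~\ref{L6} and (O4), there are small rational numbers $0<a<b$, with
$F_a\in V$, and a definable homeomorphism of $\R^n$ taking $X(F_b)$ onto
$X(F_a)$. It is bi-Lipschitz with some integer constant $C$. Applying
definable choice to the parameters in its definition, we may assume that
it is given by a formula $\psi$ without parameters outside $\K$.

The assertion that $\psi$ defines a $C$-bi-Lipschitz homeomorphism of
$\R^n$ taking $X(F_b)$ onto $X(F_a)$ is a sentence about the pair. By
Theorem~\ref{T3} it holds for all nearby pairs. The map
$(F_0,F_1)\mapsto(F_a,F_b)$ is a linear homeomorphism of $\E^2$. So we may
keep $F_b$ fixed and replace $F_a$ by any $G$ in a neighborhood
$U\subset V$ of $F_a$. We obtain $C$-bi-Lipschitz homeomorphisms
$\kappa_G$ taking $X(F_b)$ onto $X(G)$.

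It remains to prove continuity. By Lemmas~\ref{L5} and~\ref{L1}, after
shrinking $U$, the closure in $I^{2n}$ of the graph of $\kappa_G$ is
$\pi(\Phi^{-1}(\overline S))$. Here $S$ is fixed and $\Phi$ depends
continuously on $G$. Let $G_\nu\to G$ in $U$ and $y_\nu\to y$ in $\R^n$.
By compactness of $I^s$, every limit point in $I^{2n}$ of
$(y_\nu,\kappa_{G_\nu}(y_\nu))$ lies in the closure of the graph of
$\kappa_G$. It is therefore $(y,\kappa_G(y))$. So $\kappa_G(y)$ is
continuous in $(G,y)$. For any $F\in U$ the maps
$h_G=\kappa_G\circ\kappa_F^{-1}$ show that $X$ is Lipschitz stable at $F$.

\medskip

{\bf Stratification.} Let $F_0$ be transversal. We define constructions
$\R^n=Z_n\supset\dots\supset Z_0\supset Z_{-1}=\varnothing$ by descending
induction, so that the following hold at $F_0$:
\begin{itemize}
\item $Z_d$ is closed, and $Y_d=Z_d\setminus Z_{d-1}$ is a $C^2$ manifold
of dimension $d$, possibly empty;
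\item each $X_i\cap Y_d$ is open and closed in $Y_d$;
\item the $Y_j$ with $j>d$ are Whitney regular over $Y_d$.
\end{itemize}
Suppose that $Z_d$, of dimension at most $d$, is given. By (O1) and (O2)
these conditions hold as soon as the closed set $Z_{d-1}$ contains a
certain definable subset of $Z_d$ of dimension less than $d$. By
Lemmas~\ref{L5} and~\ref{L2}, $Z_d=\bigcup_j\pi(B_j)$ near $F_0$. We
include in $Z_{d-1}$ the closures of the sets $\pi(B_j)$ with $j<d$ as
well. The $B_j$ with $j>d$ are empty at $F_0$, so $Y_d\subset\pi(B_d)$.

This inclusion and the three conditions are sentences. So they hold for
all $F$ near $F_0$. For these $F$ the $d$-manifold $Y_d$ is open in $Z_d$
and is covered by the smooth immersion $B_d\to Z_d$. Hence it is smooth.
It has finitely many components by Lemmas~\ref{L5} and~\ref{L3}. These
components are the required strata. \qed

\subsection*{Proof of Theorem \ref{T5}}

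The main point is a bound for the number of solutions in a small window
which does not depend on the map. A solution of $s$ equations in $s$
unknowns is {\it non-degenerate\/} if the Jacobian does not vanish at it.

\begin{lemma}
\label{L7}
Let $e=(e_1,\dots,e_s)$ be elementary functions on $\R^s$. There are a
number $L$ and a residual set of $F\in\E$ with the following property. For
every $c^0$ and all windows $w$ sufficiently close to $(c^0,0)$, the
system $e(z,F^w)=0$ has fewer than $L$ non-degenerate solutions in $I^s$.
\end{lemma}

\begin{proof}
We show that unbounded multiplicity is a condition of infinite codimension
in the sense of Tougeron \cite{To}.

Call the numbers $c_{ji}+\varepsilon z_l$ the {\it nodes\/} of $(w,z)$.
The functions $e(z,F^w)$ and their first derivatives in $z$ are
polynomials in $w$, $z$ and divided differences of $F$ at these nodes. Each
node is repeated at most $r$ times, for some $r$. These expressions also
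make sense for complex $w,z$ and entire $F$.

For $w$ and $z^1,\dots,z^L$, let $\theta$ list each node of each
$(w,z^i)$ exactly $r$ times. Let $D+1=D(L)+1$ be the length of this list.
Let
$$
Z_L\subset\C^{D+1}\times\Pol_D^\C
$$
be the set of pairs $(\theta,P)$ such that, for some complex $w$, the
system $e(z,P^w)=0$ has $L$ distinct non-degenerate complex solutions
whose list of nodes is $\theta$. By Chevalley's theorem $Z_L$ is
constructible, so its closure is algebraic. By the interpolation property,
an entire map $F$ has $L$ such solutions with list $\theta$ if and only if
$(\theta,R_\theta F)\in Z_L$. If a smooth map $F$ has $L$ such real
solutions in a window, then again $(\theta,R_\theta F)\in Z_L$.

Let $V_L\subset\Pol_{D(L)}^\C$ be the algebraic set of those $P$ for
which, for every $L'\le L$, the truncation $P'\in\Pol_{D(L')}^\C$ of $P$
satisfies $(0,P')\in\overline{Z_{L'}}$. We claim that
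\begin{equation}
\label{F1}
\codim V_L\to\infty\quad\text{as }L\to\infty.
\end{equation}

The set $V_{L+1}$ lies in the preimage of $V_L$ under truncation, so the
codimension does not decrease. Suppose that it has a constant finite value
for $L\ge L_0$. For such $L$, each irreducible component of $V_{L+1}$ of
this codimension is the full preimage of a component of $V_L$. As there
are finitely many components, the preimage of one component of $V_{L_0}$
lies in $V_L$ for all $L\ge L_0$. Let $P_0$ be a point of this component,
and put $\Pol=\Pol^\C_{D(L_0)}$.

Choose an entire map $H$ such that, for every $L\ge L_0$, the map
$$
\Psi_L:\C^{D+1}\times\Pol\to\C^{D+1}\times\Pol_D^\C,\qquad
\Psi_L(\theta,Q)=(\theta,R_\theta(H+Q)),
$$
is transversal to a fixed stratification compatible with $Z_L$. Such an
$H$ exists by Baire's theorem: transversality on a compact set is an open
condition, and it is dense by Sard's theorem, since we can add elements of
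$\Pol_D^\C$ to $H$.

Choose $Q_0\in\Pol$ so that the truncation of $H+Q_0$ in $\Pol$ is $P_0$.
Then $\Psi_L(0,Q_0)\in\overline{Z_L}$ for all $L\ge L_0$. By (T) there are
points $(\theta,Q)$ arbitrarily close to $(0,Q_0)$ with
$\Psi_L(\theta,Q)\in Z_L$. So for every $L$ there are $Q$ and $w$ for
which the system $e(z,(H+Q)^w)=0$ has at least $L$ non-degenerate
solutions with all nodes in the closed unit disc. But the set of such
solutions forms a family of discrete sets, with parameters $(Q,w)$,
definable by restricted analytic functions. This contradicts (O5) and
proves \eqref{F1}.

Choose $L$ with $\codim V_L>pq$. The real points of $V_L$ also have
codimension greater than $pq$. For $c\in(\R^q)^p$ let $F^c$ be the map
with components $F_j(c_j+x)$. By Sard's and Baire's theorems, for $F$ in a
residual set we have $R_0F^c\notin V_L$ for all $c$.

Fix such an $F$ and a point $c^0$. Replacing $F$ by $F^{c^0}$, assume that
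$c^0=0$. For some $L'\le L$ we have $(0,R_0F)\notin\overline{Z_{L'}}$.
Hence $(\theta,R_\theta F)\notin Z_{L'}$ for all small real $\theta$. As
$w\to0$, the nodes tend to zero uniformly in $z\in I^s$. So for small $w$
there are fewer than $L'$ non-degenerate solutions.
\end{proof}

Enumerate all square systems $e^1,e^2,\dots$ of elementary functions, and
let $L_1,L_2,\dots$ be the bounds from Lemma~\ref{L7}. Let $\mathcal G$
consist of the maps $F$ which satisfy the conclusion of that lemma for all
the systems, and for which $F^w$ is transversal for all rational $w$. Since
$F\mapsto F^w$ is a homeomorphism of $\E$, the set $\mathcal G$ is residual.

Let $\mathcal W_\nu$ be the set of transversal maps $G$ such that, for
each $i\le\nu$, the system $e^i(z,G)=0$ has fewer than $L_i$
non-degenerate solutions in the cube. For $F\in\mathcal G$ and any $\nu$
and $c^0$, we have $F^w\in\mathcal W_\nu$ for all rational $w$ close
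enough to $(c^0,0)$. So it suffices to find a $\nu$ for which the germs of
the tuples $X(G)$, $G\in\mathcal W_\nu$, have finitely many topological
types.

Suppose that there is none. Choose $G_\nu\in\mathcal W_\nu$ and points
$\xi_\nu$ such that the germs of $X(G_\nu)$ at $\xi_\nu$ have pairwise
different types. The tails of the sequence $G_\nu$ satisfy (A1). Let $A$
be a basic set with $\dim A\le0$. By Lemma~\ref{L2} with $d=0$, each point
of $A(G_\nu)$, for large $\nu$, is a non-degenerate solution of one of
finitely many fixed systems. Hence the cardinality of $A(G_\nu)$ is
bounded for large $\nu$. There are countably many sets $A$. After passing
to a diagonal subsequence, the tails therefore satisfy (A2) too.

By Lemma~\ref{L5} the eventually true sentences have an o-minimal model.
In this model triangulate affine $n$-space compatibly with $X$, using (O1).
We get a formula $\psi$, a union $\Delta$ of open faces of a standard
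simplex, and unions of open faces $\Delta_i\subset\Delta$, such that the
following sentence holds in the model: ``for some values of the
parameters, $\psi$ defines a homeomorphism of affine $n$-space onto
$\Delta$ taking each $X_i$ onto $\Delta_i$''. This sentence is not
eventually false, so it is eventually true. For large $\nu$ the tuple
$(\R^n,X(G_\nu))$ is thus homeomorphic to $(\Delta,(\Delta_i))$. The type
of the germ of the latter tuple is constant along each of its finitely
many faces. This contradicts the choice of the $\xi_\nu$. \qed

\subsection*{Proof of Theorem \ref{T1}}

By Nash's theorem \cite{Na} we may regard $M$ as a smooth semialgebraic
submanifold of the interior of $I^q$, defined over a suitable field $\K$.
Take $p=n$. The restriction $\E\to C^\infty(M,\R^n)$ is continuous and has
a continuous linear right inverse, given by a tubular neighborhood and a
cut-off function. In particular it is open. Hence Theorem~\ref{T4} and the
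last assertion of Theorem~\ref{T3} hold for maps $f:M\to\R^n$.

The sets $f(M)$, $K$ and $K_{ij}$ are constructions; for $K$ this is
Carath\'eodory's theorem. So is the compact set $\Sigma_2$ of points near
which $\partial K$ is not a $C^2$ hypersurface. The definition of $\Sigma$
involves infinitely many derivatives and is not a formula. We shall show
that $\Sigma=\Sigma_2$ generically.

We first note that generic embeddings have the following property.
\begin{itemize}
\item[(G)] The points at which any hyperplane is tangent to $f(M)$ are
affinely independent.
\end{itemize}
Indeed, let $2\le m\le n+1$. Tangency to a given hyperplane at $m$ points
imposes $m(k+1)$ conditions on a multijet. Affine dependence of the $m$
points imposes $n-m+1$ more. Hyperplanes depend on $n$ parameters, so the
excluded multijets have codimension at least $mk+1$. By multijet
transversality (G) holds on a dense set. It is a sentence, so by
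Theorem~\ref{T3} it holds on an open dense set.

Under (G) the image of each non-empty open subset of $M$ has a convex hull
with interior points. Each support hyperplane meets $K$ in a simplex whose
vertices are its points of tangency. As in \cite{B}, we call it the {\it
support simplex}.

\begin{lemma}
\label{L8}
For generic $f$, each point $\xi\in\partial K\setminus\Sigma_2$ lies in
the relative interior of the support simplex of its support hyperplane,
and $\partial K$ is smooth near $\xi$.
\end{lemma}

\begin{proof}
We take $f$ in an open dense set on which (G) holds and $\Sigma_2$ is
Lipschitz stable. Let $(y,t)\in\R^{n-1}\times\R$ be affine coordinates in
which the support hyperplane is $t=0$ and $K\subset\{t\ge0\}$. Let
$x_1,\dots,x_m$ be the zeros of the function $h=t\circ f\ge0$.

\smallskip
{\bf Case of non-degenerate zeros.} In this case we use only (G). For
small $b\in\R^{n-1}$ the function $t-\langle b,y\rangle$ on $f(M)$ has a
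non-degenerate local minimum $p_i(b)$ near $f(x_i)$, with value
$\varphi_i(b)$. Its global minimum is $\min_i\varphi_i(b)$. We have
$\nabla\varphi_i=-y(p_i(b))$, so by (G) the functions
$\varphi_i-\varphi_1$, $i>1$, have independent differentials.

Let $\mathcal N$ be the set of pairs $(b,\eta)$, where $\eta\in K$ lies on
the support hyperplane of slope $b$. The map
$(b,\lambda)\mapsto(b,\sum\lambda_ip_i(b))$, where $\sum\lambda_i=1$, is a
smooth embedding. It identifies $\mathcal N$ with the set
$$
\lambda_i\ge0,\qquad
\lambda_i\bigl(\varphi_i(b)-\min_j\varphi_j(b)\bigr)=0
\qquad(i=1,\dots,m).
$$
Near a point outside $\Sigma_2$, the boundary is a $C^2$ graph
$t=\gamma(y)$. There $\mathcal N$ is the $C^1$ manifold
$\{b=\nabla\gamma(y),\ t=\gamma(y)\}$.

Consider a point of the simplex at which exactly one barycentric
coordinate vanishes, say $\lambda_m$. Near this point $\mathcal N$ is the
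product of a manifold and the corner
$\{u\ge0,\ \lambda_m\ge0,\ u\lambda_m=0\}$, where
$u=\varphi_m-\varphi_1$. This is not a $C^1$ submanifold, so the point
lies in $\Sigma_2$. Since $\Sigma_2$ is closed, it contains the whole
relative boundary of the simplex.

Hence $\xi$ lies in the relative interior. Near $(0,\xi)$ the set
$\mathcal N$ is then the smooth manifold $\varphi_1=\dots=\varphi_m$. Its
projection to $y$ is a $C^1$ diffeomorphism, and therefore a smooth one.
Thus $\gamma$ is smooth.

\smallskip
{\bf Case of a degenerate zero.} We show that this case is impossible. Let
$x_1$ be degenerate. Take a coordinate ball $|u|\le1$ centered at $x_1$
and containing no other zero. Among the affine functions of $u$ which do
not exceed $h-\varepsilon|u|^2$ on the ball, let $\ell_\varepsilon$ have
the greatest value at the origin. Then the origin lies in the convex hull
of the zeros of the non-negative function
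$h-\varepsilon|u|^2-\ell_\varepsilon$. The origin is not itself a zero,
because the Hessian there has a negative eigenvalue. So there are at least
two zeros.

We have $\ell_\varepsilon\le h$ and $-\varepsilon\le\ell_\varepsilon(0)\le0$.
Hence the $\ell_\varepsilon$ are bounded, and any limit of them as
$\varepsilon\to0$ is an affine minorant of $h$ vanishing at the origin.
Since $dh(0)=0$, we get $\ell_\varepsilon\to0$. So the zeros tend to $x_1$.

Let $\chi$ be a cut-off function supported in the ball and equal to $1$
near $x_1$. For small $\varepsilon$ the function
$h-\chi\cdot(\varepsilon|u|^2+\ell_\varepsilon)$ is non-negative and
vanishes at two points $x_1',x_1''$ near $x_1$. Add to it a small
non-negative function whose zeros are exactly
$x_1',x_1'',x_2,\dots,x_m$ and are non-degenerate. Replacing $h$ by the
result gives an embedding $g$ arbitrarily close to $f$.

By the first case, the simplex with vertices $g(x_1'),g(x_2),\dots,g(x_m)$
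lies in $\Sigma_2(g)$. It contains points tending to $\xi$ as $g\to f$. By
stability $\xi\in\Sigma_2(f)$, a contradiction.
\end{proof}

So on an open dense set of embeddings the marked hull is a tuple of
constructions. Assertions 1) and 3) follow from Theorem~\ref{T4}. For 2),
apply stability to a polynomial map close to $f$ and use the
Tarski--Seidenberg theorem. \qed

\subsection*{Proof of Theorem \ref{T2}}

{\bf Case $n-k\le2$.} Let $f$ satisfy (G), and let $\xi\in\partial K$. Let
$T\subset M$ be the set of all points of tangency of all support
hyperplanes through $\xi$. We claim that $T$ has at most $2n$ points.

Write $\xi$ as a convex combination of points of $f(M)$ with positive
weights, and let $f(x)$ be one of them. An affine function which is
non-negative on $K$ and vanishes at $\xi$ also vanishes on the tangent
plane to $f(M)$ at $f(x)$. Such functions therefore form a closed convex
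cone of dimension at most $n-k\le2$. The cone contains no line, because $K$
has interior points. So it is generated by at most two functions. The set
$T$ is the union of their zero sets on $M$, and by (G) each of these has
at most $n$ points. This proves the claim.

Next let $W$ be any compact neighborhood of $T$, and let $K_W$ be the
convex hull of $f(W)$. We claim that $K_W$ and $K$ have the same germ at
$\xi$. As $\eta\in\partial K$ tends to $\xi$, the support hyperplanes
through $\eta$ accumulate only to support hyperplanes through $\xi$. For
$\eta$ close to $\xi$ their points of tangency lie in $W$, and so
$\eta\in K_W$. Each point of $K$ near $\xi$ lies on a segment joining such
an $\eta$ to a fixed interior point of $K_W$. This proves the claim.

The germs of $f(W)$ and $f(M)$ at $\xi$ also coincide, since
$f^{-1}(\xi)\subset T$. The germs of $\Sigma_2$ and $K_{ij}$ are
determined by the germ of $K$.

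For each $m\le2n$, apply Theorem~\ref{T5} with $q=k$ and $p=mn$. Write
$F=(F^1,\dots,F^m)$ with $F^i:\R^k\to\R^n$. Take as $X$ the set
$\bigcup_iF^i(I^k)$, its convex hull, and the sets $\Sigma_2$ and $K_{ij}$
of this hull. We obtain residual sets $\mathcal G_m$ and finite lists. The
union of these lists depends only on $k$ and $n$. We show that it has the
required property.

Choose countably many tuples of charts $\iota_1,\dots,\iota_m:\R^k\to M$,
$m\le2n$, with disjoint images within each tuple. Choose them so that any
$m$ distinct points of $M$ have the form $\iota_i(c_i)$ for one of the
tuples, with all $c_i$ interior to $I^k$. Let $\chi$ be a smooth compactly
supported function on $\R^k$ equal to $1$ on $I^k$. For
$H\in C^\infty(\R^k,\R^n)^{2n}$ and each tuple of charts put
$$
F^i=\chi\cdot(f\circ\iota_i)+(1-\chi)H^i\qquad(i=1,\dots,m).
$$
The map $(f,H)\mapsto F$ is a continuous linear surjection of Fr\'echet
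spaces, hence open. So the pairs $(f,H)$ for which $F\in\mathcal G_m$ for
all tuples of charts form a residual set. The corresponding maps $f$ are
dense.

Take such an $f$ satisfying (G) and $\Sigma=\Sigma_2$. Given $\xi$, write
$T=\{\iota_i(c_i)\}$. Choose a rational window $w$ with $\varepsilon$
small, in which all components of $F^i$ have a common center at distance
less than $\varepsilon/2$ from $c_i$. Then
$\bigcup_i(F^w)^i(I^k)=f(W)$ for a compact neighborhood $W$ of $T$. By
Theorem~\ref{T5} and the second claim, the germ of the marked hull at
$\xi$ belongs to our list. This holds for a dense set of embeddings. By
the stability in Theorem~\ref{T1}, it holds for all generic ones.

\medskip

{\bf Case $n-k\ge3$.} Use coordinates
$(u,v,t)\in\R^k\times\R^{n-k-1}\times\R$. Since $n-k-1\ge2$, there are
convex polytopes $Q\subset\R^{n-k-1}$ with $0$ in the interior and with an
arbitrarily large number of vertices $v_1,\dots,v_L$.

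Write $S^k=\{|u|^2+(t-1)^2=1\}$, and let $x_0$ be its point $(0,0)$.
Choose disjoint non-empty open sets $W_0,\dots,W_L\subset S^k$ with
$x_0\in W_0$. For $i\ge1$ choose a smooth function $\chi_i\ge0$ with
maximum $1$ and with compact support in $W_i$. Consider the embedding
$$
f(u,t)=\Bigl(u,\ t\sum_{i=1}^L\chi_iv_i,\ t\Bigr).
$$
Let $g$ be a generic embedding close to $f$. After an affine change of
coordinates close to the identity, $g(x_0)=0$ and the tangent plane at
this point is $\{v=0,\ t=0\}$. The $v$- and $t$-components of $g-f$ are
$C^2$-small and vanish at $x_0$ together with their differentials.
Therefore $t\circ g>0$ outside $x_0$, and the ratio
$\rho=(v\circ g)/(t\circ g)$ is uniformly close to $\sum\chi_iv_i$ there.

The support hyperplanes through the origin are given by the non-zero
functions $at-\langle b,v\rangle$ with $a\ge\sup\langle b,\rho\rangle$. If
$b=0$, the only point of tangency is $x_0$. If $|b|=1$, then $a$ is
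bounded away from zero, because $0$ is interior to $Q$. Outside the
supports of the $\chi_i$ the ratio $\rho$ is small. So in both cases all
points of tangency lie in $\bigcup W_i$. By compactness the same is true
for support hyperplanes through all boundary points in some neighborhood
$O$ of the origin.

For each $i\ge1$ choose $b$ whose maximum on $Q$ is attained only at
$v_i$. Then $\langle b,\rho\rangle$ attains its supremum at a point
$x_i\in W_i$. So the segment $[0,g(x_i)]$ lies in $\partial K$.

By (G), each $\eta\in\partial K$ is in exactly one way a convex
combination of distinct points of $g(S^k)$ with positive weights. For
$\eta\in O\cap\partial K$, let $\Lambda(\eta)$ be the set of those $i$ for
which one of these points lies in $g(W_i)$. It has at most $n$ elements.
By uniqueness and compactness, $\Lambda(\eta')\supset\Lambda(\eta)$ for
$\eta'$ near $\eta$. If $\eta\notin\Sigma$, then by Lemma~\ref{L8} the
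combination involves all points of tangency of the unique support
hyperplane at $\eta$. In that case also
$\Lambda(\eta')\subset\Lambda(\eta)$ for $\eta'$ near $\eta$. So $\Lambda$
is locally constant on $O\cap(\partial K\setminus\Sigma)$.

The index $i$ belongs to $\Lambda(\eta)$ at the points of $O$ on the open
segment $(0,g(x_i))$. By Theorem~\ref{T1}, 3), the set
$\partial K\setminus\Sigma$ is dense in $\partial K$. Hence each of the
indices $1,\dots,L$ occurs at smooth points arbitrarily close to the
origin. Consequently $\partial K\setminus\Sigma$ has at least $L/n$
components in every neighborhood of the origin contained in $O$.

Finally, consider the least number of components of
$\partial K\setminus\Sigma$ attained in arbitrarily small open
neighborhoods of a point. It is a topological invariant of the germ of
$(K,\Sigma)$. By Theorem~\ref{T1}, 2), it is finite for generic
embeddings. We have shown that it takes arbitrarily large values on open
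sets of embeddings, so no finite list of types exists. \qed

\end{document}
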